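\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\df}{\operatorname{def}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}
\title{Bounded degree universality in dense and randomly perturbed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cF(n,\Delta)$ be the family of $n$-vertex graphs with maximum degree at most $\Delta$, and let $G_\alpha$ be any $n$-vertex graph with minimum degree at least $\alpha n$. For every $\Delta\ge2$ we determine when linearly many random edges make $G_\alpha$ universal for $\cF(n,\Delta)$: this is guaranteed if and only if $\alpha>\frac{\Delta-1}{\Delta+1}$. For graphs of maximum degree two and girth at least $\ell$ the condition is $\alpha>1/\ell$, which answers a question of Parczyk.

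Without random edges, the Bollob\'as--Eldridge--Catlin conjecture asserts that minimum degree $\frac{\Delta n-1}{\Delta+1}$ gives universality. Lin and Yang recently proved this for fixed $\Delta$ and large $n$. We prove it for all $\Delta\le n^{c}$ and all graphs that have at least $(\Delta+1)^{1/c}$ vertices outside copies of $K_{\Delta+1}$, where $c>0$ is an absolute constant. Both proofs use Brouwer's theorem to obtain a version of Hall's theorem in which the lists depend on earlier choices.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem in extremal graph theory is to find the minimum degree that forces a given spanning subgraph. Hajnal and Szemer\'edi~\cite{HS} solved it for clique factors: if $r$ divides $n$, then minimum degree $(1-1/r)n$ forces $n/r$ disjoint copies of $K_r$. In the binomial random graph $G(n,p)$ one asks instead for the \emph{threshold}, the order of $p$ from which on the subgraph appears asymptotically almost surely (a.a.s.).

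In both settings the $K_{\Delta+1}$-factor is expected to be the hardest graph of maximum degree $\Delta$ to find. The main obstacle to proving this is that a general graph of bounded degree may be an expander, and then it cannot be cut into small pieces to be embedded separately.

\subsection{Randomly perturbed graphs}
Throughout, $G_\alpha$ is an arbitrary $n$-vertex graph with $\delta(G_\alpha)\ge\alpha n$. Bohman, Frieze, and Martin~\cite{BFM} began the study of $G_\alpha\cup G(n,p)$ by showing that, for each $\alpha>0$, it is a.a.s.\ Hamiltonian once $p\ge C/n$. The same linear number of random edges gives all bounded degree spanning trees at once~\cite{trees}.

For denser subgraphs the answer depends on $\alpha$. Han, Morris, and Treglown~\cite{HMT} proved that the threshold for a $K_r$-factor is $n^{-2/k}$ when $2\le k\le r$ and $1-k/r<\alpha<1-(k-1)/r$; see~\cite{AKRT} for the endpoints. In particular, linearly many random edges lower the minimum degree needed for a $K_r$-factor from $(1-1/r)n$ to about $(1-2/r)n$.

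\subsection{Universality}
A graph is \emph{$\cF$-universal} if all members of the family $\cF$ are among its subgraphs. We write $\cF(n,\Delta)$ for the $n$-vertex graphs of maximum degree at most $\Delta$. Campos, Morris, Morris, and Riordan~\cite{CMMR} showed that $G(n,p)$ is a.a.s.\ $\cF(n,\Delta)$-universal for $p\ge n^{-2/(\Delta+2)+\eps}$. In the perturbed model, Parczyk~\cite{P} obtained $\cF(n,2)$-universality for $\alpha>0$ and $p=\omega(n^{-2/3})$. B\"ottcher, Parczyk, Sgueglia, and Skokan~\cite{square} then settled the case $\Delta=2$ for every $\alpha$, showing in particular that $p\ge C/n$ suffices when $\alpha>1/3$. Our main result determines, for every $\Delta$, when linearly many random edges suffice.

\begin{thm}\label{thm:main}
For every $\Delta\ge2$ and $\alpha>\frac{\Delta-1}{\Delta+1}$ there is a constant $C$ such that, for any $G_\alpha$ and $p\ge C/n$, a.a.s.\ $G_\alpha\cup G(n,p)$ is $\cF(n,\Delta)$-universal.
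\end{thm}

Both bounds are optimal. Let $r=\Delta+1$, and let $G_\alpha$ be complete apart from an independent set $A$ of size $\lfloor(1-\alpha)n\rfloor$. Suppose that $\alpha\le\frac{\Delta-1}{\Delta+1}$ and $p=C/n$. A.a.s.\ $\Omega(n)$ vertices of $A$ are isolated in $G(n,p)$ and only $o(n)$ lie in its triangles. So $\lfloor n/r\rfloor$ disjoint copies of $K_r$ would cover at most $2n/r-\Omega(n)$ vertices of $A$, which is too few. If $\alpha<\frac{\Delta}{\Delta+1}$, these copies need $\Omega(n)$ random edges inside $A$. Thus the threshold is $1/n$ for all $\frac{\Delta-1}{\Delta+1}<\alpha<\frac{\Delta}{\Delta+1}$.

Let $\cF^\ell(n,2)$ consist of the members of $\cF(n,2)$ with no cycle shorter than $\ell$. Parczyk~\cite{P} showed that $p=\omega(1/n)$ gives $\cF^\ell(n,2)$-universality when $\ell$ is at least about $10^6\alpha^{-3}$, and asked for the optimal dependence. Our proof gives it.

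\begin{thm}\label{thm:girth}
For every $\ell\ge3$ and $\alpha>1/\ell$ there is a constant $C$ such that, for any $G_\alpha$ and $p\ge C/n$, a.a.s.\ $G_\alpha\cup G(n,p)$ is $\cF^\ell(n,2)$-universal.
\end{thm}

For the $C_\ell$-factor alone see~\cite{cycles}. The theorem fails at $\alpha=1/\ell$ for the complete bipartite graph with a side of size $\lceil n/\ell\rceil$. Indeed, all but $o(n)$ cycles of a $C_\ell$-factor need a vertex of this side, and $\Omega(n)$ of them need two.

Our method also applies when there are no random edges. Bollob\'as and Eldridge~\cite{BE} and Catlin~\cite{Cat} conjectured that every $n$-vertex graph with minimum degree at least $\frac{\Delta n-1}{\Delta+1}$ is $\cF(n,\Delta)$-universal. This was proved for $\Delta=2$ in~\cite{AB}, and for large $n$ when $\Delta=3$~\cite{CSS} and for bipartite graphs of bounded degree~\cite{Cs}. Weaker general bounds were given in~\cite{SS,KKY}. Recently Lin and Yang~\cite{LY} proved the conjecture for every fixed $\Delta$ and $n\ge n_0(\Delta)$; they also record that Kun announced a proof for large $n$ in 2009. We allow $\Delta$ to be a power of $n$.

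\begin{thm}\label{thm:poly}
There is an absolute constant $C$ such that the following holds for all $\Delta\ge2$, $r=\Delta+1$, and $n\ge r^C$. An $n$-vertex graph $G$ contains $F\in\cF(n,\Delta)$ if
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\delta(G)\ge(1-1/r-r^{-C})n$ and $F$ is $K_r$-free, or
\item $\delta(G)\ge\frac{\Delta n-1}{\Delta+1}$ and at least $r^C$ vertices of $F$ lie in no copy of $K_r$.
\end{enumerate}
\end{thm}

In particular, the conjecture holds with room to spare for all connected graphs of maximum degree up to a fixed power of $n$. We do not obtain the whole conjecture in this range, since graphs that are a $K_r$-factor apart from fewer than $r^C$ vertices are not covered. Nor do we determine the perturbed threshold for $\alpha\le\frac{\Delta-1}{\Delta+1}$.

\subsection{Proof sketch}
In a random ordering of a $\Delta$-regular graph $F$, the number $j$ of earlier neighbours of a vertex is uniform on $\{0,\dots,\Delta\}$. This is the familiar observation behind the Caro--Wei bound; see also~\cite{AKS}. Embed $F$ in this order into a graph in which each vertex has at most $n/(\Delta+1)$ non-neighbours. Whatever has been done before, a vertex has a list of at least $(1-j/(\Delta+1))n$ possible images. These sizes are just enough for Hall's condition. The difficulty is that the lists depend on the choices, and we resolve this circularity with Brouwer's fixed point theorem.

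For Theorems~\ref{thm:main} and~\ref{thm:girth} we apply this idea in a reduced graph of $G_\alpha$ and let each vertex ignore one earlier neighbour. This halves the number of forbidden images. The ignored edges form small trees, which we find in $G(n,p)$. Vertices that find no free image are inserted by switching, using the reservoir technique of~\cite{BMPP,trees,P}. For Theorem~\ref{thm:poly} we cannot use regularity, so we apply Brouwer's theorem to a low-dimensional projection of the possible obstructions to Hall's condition.

Section~\ref{sec:overview} reduces Theorems~\ref{thm:main} and~\ref{thm:girth} to a deterministic statement, which we prove in Section~\ref{sec:embed}. The lemmas used there are proved in Section~\ref{sec:aux}. Section~\ref{sec:poly} proves Theorem~\ref{thm:poly} and can be read independently.

\subsection{Notation and tools}
We write $N[x]=N(x)\cup\{x\}$, and $a\pm b$ stands for a number in $[a-b,a+b]$. We use the inequalities of Chernoff, Hoeffding, and McDiarmid freely. We also use Janson's inequality~\cite[Theorem~2.14]{JLR}: if $X$ counts the members of a family of edge sets that lie in $G(n,p)$, then $\mathbb P(X\le\mathbb EX/2)\le\exp(-(\mathbb EX)^2/(8\bar\Delta))$. Here $\bar\Delta$ is the expected number of ordered intersecting pairs of members in $G(n,p)$.

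A pair $(A,B)$ of disjoint vertex sets is \emph{$\eps$-regular} if the density between any $A'\subseteq A$ and $B'\subseteq B$ with $|A'|\ge\eps|A|$ and $|B'|\ge\eps|B|$ is within $\eps$ of that of $(A,B)$. The degree form of the regularity lemma~\cite{KS} gives the following.

\begin{lem}\label{lem:reg}
For every $\eps>0$ there is a $K$ such that the following holds for all $\alpha,d>0$ and large $n$. Every $G_\alpha$ has a spanning subgraph $G'$ and a vertex partition $V_0,\dots,V_k$ with $k\le K$, $|V_0|\le\eps n$, and $|V_1|=\dots=|V_k|=m$, together with a graph $R$ on $[k]$ with $\delta(R)\ge(\alpha-d-2\eps)k$, such that for each $ij\in E(R)$ the pair $(V_i,V_j)$ is $\eps$-regular in $G'$ with density $d_{ij}\ge d$.
\end{lem}

We also need the lemma of Johnson and Lindenstrauss~\cite{JL}, in its inner product form.

\begin{lem}\label{lem:JL}
For any $N\ge2$ Euclidean vectors of norm at most $\rho$ and any $0<\delta<1$, there is a linear map into $\mathbb R^k$ with $k=O(\delta^{-2}\log N)$ that changes each of their inner products, including the squared norms, by at most $\delta\rho^2$.
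\end{lem}

\section{Overview of the proof of Theorems~\ref{thm:main} and~\ref{thm:girth}}\label{sec:overview}

The following definition covers both theorems.

\begin{defn}
Let $\Delta\ge2$ and $0<\theta<1$ with $\Delta\le2/\theta$. A graph $F\in\cF(n,\Delta)$ is \emph{$(\theta,h)$-layered} if
\begin{enumerate}[label=(\textbf{L\arabic*})]
\item\label{L1} every edge lies in at most $2/\theta-2$ triangles, and
\item\label{L2} $V(F)$ has an ordered partition into $h$ independent sets, the \emph{layers}, such that for $2\le j\le\Delta$ at most $(1-j\theta/2)n$ vertices have $j$ or more neighbours in earlier layers.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:layer}
If $0<\theta<2/(\Delta+1)$, then there is an $h$ such that for large $n$ every $F\in\cF(n,\Delta)$ is $(\theta,h)$-layered. Every $F\in\cF^\ell(n,2)$ is $(1-1/\ell,2\ell)$-layered.
\end{lem}

Until the end of Section~\ref{sec:aux} we fix $\Delta$, $\theta$, and $h$ as in the definition, and $\alpha$ with $1-\theta<\alpha<1$. Put
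\[
\gamma=(\alpha+\theta-1)/4,\qquad d=\gamma/2,\qquad\mu=(d/2)^\Delta/2,\qquad T=(\Delta+1)^{2h+\Delta+2},
\]
and choose further constants from right to left, with $b$ an integer, so that
\[
1/n\ll1/C\ll1/K\ll\eps\ll1/b\ll\zeta\ll\kappa\ll\nu\ll\gamma,\,1/T.
\]
Given $G_\alpha$, fix $G'$, $V_0,\dots,V_k$, and $R$ by Lemma~\ref{lem:reg}. For a vertex $v$, let $\Gamma(v)$ be the set of $j\in[k]$ for which $v$ has at least $dm/2$ neighbours in $V_j$ in $G_\alpha$. The minimum degree gives
\begin{equation}\label{eq:deg}
|[k]\setminus N_R(i)|,\ |[k]\setminus\Gamma(v)|\le(\theta-3\gamma)k\qquad\text{for all $i$ and $v$.}
\end{equation}

We need the random graph to contain small trees that are in typical position with respect to $G'$. A \emph{task} consists of
\begin{itemize}
\item a tree on $[t]$ with $t\le T$, indices $i_1,\dots,i_t\in[k]$, and \emph{target sets} $A_x\subseteq V_{i_x}$ for $x\in[t]$;
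\item a graph $J$ on $[t]$ of maximum degree at most $\Delta$, with $i_xi_{x'}\in E(R)$ for all $xx'\in E(J)$;
\item at most $2T\Delta b$ \emph{tests} $(S,W)$, where $S\subseteq[t]$, $|S|\le2\Delta$, and $W\subseteq V_j$ for some $j$ that is adjacent in $R$ to all $i_x$ with $x\in S$.
\end{itemize}
All the sets $A_x$ and $W$ must have size at least $\zeta^2m$. A \emph{solution} is a tuple of distinct vertices $y_x\in A_x$ that maps $J$ into $G'$ and satisfies, for each test,
\[
\Big|W\cap\bigcap_{x\in S}N_{G'}(y_x)\Big|=|W|\prod_{x\in S}(d_{i_xj}\pm\eps).
\]
It is a \emph{$G$-solution} if it also maps the tree into the graph $G$.

\begin{defn}
A graph $G$ on $V(G_\alpha)$ is \emph{$p$-good} if the following holds for every task.
\begin{enumerate}[label=(\textbf{A\arabic*})]
\item\label{A1} There are at least $\frac12p^{t-1}\mu^t\prod_x|A_x|$ different $G$-solutions.
\item\label{A2} At most $2p^{t-1}m^t$ tuples of distinct vertices $y_x\in V_{i_x}$ map the tree into $G$.
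\end{enumerate}
\end{defn}

\begin{prop}\label{prop:good}
If $p\ge C/n$, then a.a.s.\ $G(n,p)$ is $p$-good.
\end{prop}

\begin{thm}\label{thm:det}
If $p>0$ and $G$ is $p$-good, then $G_\alpha\cup G$ contains every $(\theta,h)$-layered $F\in\cF(n,\Delta)$.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:girth}]
For Theorem~\ref{thm:main} choose $\theta$ with $1-\alpha<\theta<2/(\Delta+1)$. For Theorem~\ref{thm:girth} take $\Delta=2$ and $\theta=1-1/\ell$. Now combine Lemma~\ref{lem:layer}, Proposition~\ref{prop:good}, and Theorem~\ref{thm:det}.
\end{proof}

The main step towards Theorem~\ref{thm:det} is to allocate the vertices of $F$ to the clusters. Given $\chi\colon V(F)\to[k]$, call an edge $xy$ of $F$ \emph{dense} if $\chi(x)\chi(y)\in E(R)$, and let $Q$ be the spanning subgraph formed by the other edges.

\begin{lem}\label{lem:alloc}
Let $F\in\cF(n,\Delta)$ be $(\theta,h)$-layered. Then there are a partition $U_1,\dots,U_k$ of $V(G_\alpha)$, a map $\chi\colon V(F)\to[k]$, and a set $Z\subseteq V(F)$ with the following properties.
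\begin{enumerate}[label=\textup{(\textbf{P\arabic*})}]
\item\label{P1} For each $i$ we have $|\chi^{-1}(i)|=|U_i|$ and $|U_i\mathbin\triangle V_i|\le\eps^{1/3}m$.
\item\label{P2} $Q$ is a forest whose components have at most $T$ vertices.
\item\label{P3} For $z\in Z$, let $D(z)$ be the union of the components of $Q$ that meet $N_F[z]$. These sets are disjoint, $F$ has no edge between two of them, and together they have at most $\sqrt\nu m$ vertices in each $\chi^{-1}(i)$.
\item\label{P4} For each $i$ and $v\in U_i$, at least $\nu^2m$ vertices $z\in Z$ satisfy $\chi(z)=i$ and $\chi(N_F(z))\subseteq\Gamma(v)$.
\end{enumerate}
\end{lem}

\section{Proof of Theorem~\ref{thm:det}}\label{sec:embed}

Apply Lemma~\ref{lem:alloc}. We build an embedding $f$ with $f(x)\in U_{\chi(x)}$, one component of $Q$ at a time.

\step1 We first set up an invariant for the candidate sets. As in the proof of the blow-up lemma by R\"odl and Ruci\'nski~\cite{RR}, we control their pairwise intersections.

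Two components of $Q$ have the same \emph{type} if some bijection between their vertex sets preserves $\chi$. Greedily partition all but $O(1)$ of the components outside $\bigcup_zD(z)$ into \emph{blocks}, each consisting of $b$ components of one type at pairwise distance at least $3$ in $F$. Split each block into \emph{groups} of $b$ vertices, one from each component, on which $\chi$ is constant.

For an unembedded vertex $x$, let $E(x)$ be the set of embedded vertices joined to $x$ by dense edges, and let $C(x)=V_{\chi(x)}\cap\bigcap_{u\in E(x)}N_{G'}(f(u))$. We maintain
\begin{equation}\label{eq:inv}
|C(x)|=m\prod_{u\in E(x)}(d_{\chi(u)\chi(x)}\pm\eps),\qquad
|C(x)\cap C(x')|=m\prod_{u\in E(x)\cup E(x')}(d_{\chi(u)\chi(x)}\pm\eps)
\end{equation}
for all unembedded $x$ and all other unembedded $x'$ in the group of $x$. These sets therefore have size at least $(d/2)^\Delta m$ and $(d/2)^{2\Delta}m$, respectively.

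Suppose that we want to embed a component $Q'$, and have chosen target sets $A_x\subseteq C(x)$ of size at least $\zeta^2m$ for its vertices. \emph{The task of $Q'$} has the tree $Q'$, these target sets, and the graph $J$ of dense edges inside $Q'$. To define its tests, let $S_x$ be the set of vertices of $Q'$ joined to $x$ by dense edges. For each unembedded $x\notin Q'$ with $S_x\ne\emptyset$ we include $(S_x,C(x))$, and also $(S_x\cup S_{x'},C(x)\cap C(x'))$ for each other unembedded $x'$ in its group. These are at most $T\Delta b$ tests. By~\ref{A1} there is a $G$-solution, and any $G$-solution preserves~\eqref{eq:inv}.

\step2 We embed the sets $D(z)$ one after another. For each of their components, let $A_x$ be the set of unused vertices of $C(x)\cap U_{\chi(x)}$, which is large enough by~\ref{P1} and~\ref{P3}. Choose a $G$-solution of the task uniformly at random. We claim that a.a.s.\ the following reservoir property holds.
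\begin{itemize}
\item[(\textbf R)] Let $v\in U_i$, and let $L$ be the common $G'$-neighbourhood in $V_i$ of at most $\Delta$ vertices, with $|L|\ge(d/2)^\Delta m$. Then at least $\kappa m$ vertices $z\in Z$ satisfy $\chi(z)=i$, $f(z)\in L$, and $f(N_F(z))\subseteq N_{G_\alpha}(v)$.
\end{itemize}

Fix $v$ and $L$, and let $z$ be as in~\ref{P4}. Put $W(z)=L$, and $W(x)=N_{G_\alpha}(v)\cap V_{\chi(x)}$ for $x\in N_F(z)$. When we start on $D(z)$, all its vertices have $C(x)=V_{\chi(x)}$ by~\ref{P3}. For each component $Q'$ of $D(z)$ consider the following stricter task. Intersect $A_x$ with $W(x)$ for $x\in Q'\cap N_F[z]$, and add the test $(S_x,C(x)\cap W(x))$ for each unembedded $x\in N_F[z]\setminus Q'$.

If the earlier components of $D(z)$ solved their stricter tasks, then $|C(x)\cap W(x)|\ge(d/2)^{2\Delta}m$ for all unembedded $x\in N_F[z]$. Hence all the stricter target sets have size at least $\mu^2m$. By~\ref{A1} and~\ref{A2}, our choice solves the stricter task with probability at least $\mu^{3T}/4$. As $D(z)$ has at most $\Delta+1$ components, $z$ is as required in (\textbf R) with probability at least $(\mu^{3T}/4)^{\Delta+1}$, whatever happened before. So the number of such $z$ dominates a binomial variable with mean at least $2\kappa m$. Chernoff's inequality and a union bound over the $O(n^{\Delta+1})$ pairs $(v,L)$ prove the claim. Fix an outcome with (\textbf R).

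\step3 We now embed the blocks one after another, and then the $O(1)$ remaining components. At the start of a block, let $Y_i$ be the set of unused vertices of $U_i\cap V_i$. Call a vertex $x$ of the block \emph{direct} if $|C(x)\cap Y_{\chi(x)}|\ge2\zeta^2m$, and \emph{indirect} otherwise. Vertices of the remaining components are indirect. Embedding one component of a block does not change the candidate sets of the others.

We claim that each $\chi^{-1}(i)$ never contains more than $5\zeta m$ indirect vertices. Consider a group in $\chi^{-1}(i)$ whose block starts when $|Y_i|\ge\zeta m$, and let $B$ be the set of its indirect vertices. Put $\pi(x)=\prod_{u\in E(x)}d_{\chi(u)i}\ge2\mu$, and define $g=\sum_{x\in B}(\pi(x)-\mathbf 1_{C(x)})$ on $V_i$. The sets $E(x)$ with $x\in B$ are disjoint, so~\eqref{eq:inv} gives
\[
\sum_{y\in V_i}g(y)^2\le|B|m+3\sqrt\eps|B|^2m,\qquad\text{while}\qquad\sum_{y\in Y_i}g(y)\ge|B|(2\mu\zeta-2\zeta^2)m\ge|B|\mu\zeta m.
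\]
By the Cauchy--Schwarz inequality, $|B|\le2(\mu\zeta)^{-2}\le\zeta b$. Such groups thus contain at most $\zeta|U_i|\le2\zeta m$ indirect vertices in total. Once $|Y_i|<\zeta m$, at most $2\zeta m$ vertices of $\chi^{-1}(i)$ are unembedded, by~\ref{P1}. This proves the claim.

To embed a component $Q'$, choose distinct unused vertices $v_x\in U_{\chi(x)}$ for its indirect vertices $x$. They exist by~\ref{P1}. For direct $x$, let $A_x$ consist of the unused vertices of $C(x)\cap U_{\chi(x)}$ other than those just chosen. For indirect $x$, let
\[
A_x=\{f(z)\in C(x): z\in Z\cap\chi^{-1}(\chi(x))\text{ has not been moved, and }f(N_F(z))\subseteq N_{G_\alpha}(v_x)\}.
\]
Each indirect vertex will move one vertex of $Z$. By (\textbf R) and the claim, $|A_x|\ge(\kappa-5\zeta)m$ for indirect $x$, so all target sets have size at least $\zeta^2m$. Take a $G$-solution $(y_x)$ of the task of $Q'$. For each indirect $x$, move the vertex $z$ with $f(z)=y_x$ to $v_x$. Then put $f(x)=y_x$ for all $x\in Q'$.

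All neighbours of a moved vertex $z$ were embedded in Step~2 and are never moved. So the move changes no candidate set, and the edges at $z$ are now mapped into $G_\alpha$. Thus $f$ remains an embedding with $f(x)\in U_{\chi(x)}$, and~\eqref{eq:inv} is preserved. After the last component we have embedded $F$.\qed

\section{Proof of auxiliary statements}\label{sec:aux}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
Fix a task and choose $y_1,\dots,y_t$ in turn. We require $y_x$ to have degree within $\eps$ of the density into the current candidate set of each later $J$-neighbour of $x$, and into the current intersection in each test involving $x$. These sets always have size at least $(d/2)^{2\Delta}\zeta^2m\ge\eps m$, so each rules out at most $2\eps m$ vertices. This leaves at least
\[
(d/2)^\Delta|A_x|-2\eps m(2T\Delta b+\Delta)-T\ge\mu|A_x|
\]
choices for $y_x$. Hence there are at least $\mu^t\prod_x|A_x|$ solutions, which settles the case $t=1$.

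Let $t\ge2$, and let $X$ be the number of $G(n,p)$-solutions. Then $\mathbb EX\ge(\mu\zeta^2/(2K))^Tn^tp^{t-1}$. Two copies of a tree that share $e\ge1$ edges share at least $e+1$ vertices, so
\[
\bar\Delta=O_T\Big(\sum_{e=1}^{t-1}n^{2t-e-1}p^{2t-2-e}\Big)=O_T\Big(\frac{(n^tp^{t-1})^2}{Cn}\Big).
\]
By Janson's inequality, \ref{A1} fails for this task with probability at most $e^{-\sqrt Cn}$. There are at most $2^{(T+2T\Delta b+1)n}$ tasks, so a.a.s.\ \ref{A1} holds for all of them.Condition~\ref{A2} concerns only boundedly many random variables. Each has mean at most $p^{t-1}m^t$, and its variance obeys the above bound for $\bar\Delta$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
Condition~\ref{L1} is immediate in both cases. For the first statement, give the vertices independent uniform labels in $[0,1]$. The probability that a vertex has at least $j$ neighbours with smaller labels is at most $1-j/(\Delta+1)$. Divide $[0,1]$ into $h_0$ equal intervals, and split the vertices with labels in each interval into $\Delta+1$ layers according to a fixed proper colouring. A vertex shares its interval with a neighbour with probability at most $\Delta/h_0$. For large $h_0$, McDiarmid's inequality shows that~\ref{L2} holds a.a.s.

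For the second statement, walk along each component and put every $\ell$th vertex into the last layer. This is an independent set of size at most $n/\ell$, and its removal leaves paths with at most $2\ell-2$ vertices. Put the $i$th vertex of each path into layer $i$. Only vertices of the last layer can have two earlier neighbours.
\end{proof}

The next lemma is our first version of Hall's theorem. Its proof uses the price adjustment map familiar from equilibrium theory. Brouwer's theorem was also used to balance colour frequencies, for a different problem, in~\cite{YY}.

\begin{lem}\label{lem:hall}
Suppose that $N$ items choose elements of $[k]$ in turn. Item $x$ has a list that depends on the earlier choices and always has size at least $\ell_x\ge1$. Let $t_1,\dots,t_k\ge0$ have sum $N$, and assume that
\[
|\{x:\ell_x\le|B|\}|\le\sum_{i\in B}t_i\qquad\text{whenever }\emptyset\ne B\subsetneq[k].
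\]
Let the variables $\xi_{x,i}$ be independent and uniform in $[0,1/k]$. Then there is a $w\in[0,1]^k$ such that, if each $x$ chooses the $i$ in its list that maximises $w_i+\xi_{x,i}$, then each $i$ is chosen $t_i$ times in expectation.
\end{lem}

\begin{proof}
Let $m_i(w)$ be the expected number of items that choose $i$. For fixed $w$ there are almost surely no ties, and then all choices are constant near $w$. Hence $m_i$ is continuous. By Brouwer's theorem there is a $w\in[0,1]^k$ with
\[
w_i=\max\{0,\min\{1,w_i+t_i-m_i(w)\}\}\qquad\text{for all }i.
\]
Thus $m_i(w)<t_i$ implies $w_i=1$, and $m_i(w)>t_i$ implies $w_i=0$.

Suppose that $m_i(w)\ne t_i$ for some $i$. The two vectors have the same sum, so both cases occur. Then two consecutive values of $w$ differ by more than $1/k$. Let $B$ be the set of indices below this gap. We have $m_i(w)\ge t_i$ for all $i\in B$, with strict inequality at least once. But an item chooses from $B$ only if its whole list lies in $B$, so $\sum_{i\in B}m_i(w)\le|\{x:\ell_x\le|B|\}|\le\sum_{i\in B}t_i$. This is a contradiction.
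\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:alloc}]
Say that $i,j\in[k]$ \emph{conflict} if $ij\notin E(R)$; in particular, each index conflicts with itself. An index is \emph{allowed} for a sequence of $j$ indices if it conflicts with at most one of its terms. For $j\le1$ all indices are allowed. By~\eqref{eq:deg} and double counting, at most $j(\theta-2\gamma)k/2$ indices are not allowed. So for $2\le j\le2/\theta$ the number of allowed indices is at least
\begin{equation}\label{eq:list}
(1-j\theta/2+2\gamma)k\ge2\gamma k.
\end{equation}
We will order $V(F)$ and give each vertex an index that is allowed for the indices of its earlier neighbours.

\smallskip\noindent\emph{The ordering.}
By the pigeonhole principle and a greedy choice, there are $k\lceil\nu m\rceil+k^2\lceil n^{2/3}\rceil\le2\nu n$ vertices of $F$, the \emph{centres}, at pairwise distance more than $2h+5$, whose neighbourhoods all induce the same graph on $[q]$ up to isomorphism, for some $q\le\Delta$. Let $Z$ consist of $k\lceil\nu m\rceil$ centres, and call the others \emph{transfer centres}. The \emph{ball} of a centre is the set of vertices within distance $h+2$ of it, and has size at most $T$.

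The ordering begins with the closed neighbourhoods of the centres. Each $N_F(z)$ is ordered as $[q]$. The centre $z$ comes after it if $z\in Z$, and before it otherwise. Next come the other vertices of the balls, layer by layer, and then all remaining vertices, layer by layer.

Each vertex will have at most one earlier neighbour in $Q$. So $Q$ will be a forest, in which all paths starting at the first vertex of a component are increasing. Increasing paths have at most $\Delta+1+2h$ vertices, which gives~\ref{P2}. Moreover, a component that meets $N_F[z]$ has its first vertex there, and an increasing path from $N_F[z]$ stays within distance $h+1$ of $z$. So $D(z)$ will lie in the ball of $z$.

\smallskip\noindent\emph{The partition.}
A \emph{pattern for $i$} is a tuple in $[k]^q$ which, followed by $i$, is an allowed assignment to $N_F[z]$ for $z\in Z$. Put $c=\gamma^{\Delta+1}$, and say that $i$ \emph{suits} a vertex $v$ if $\Gamma(v)^q$ contains at least $ck^q$ patterns for $i$.

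By~\ref{L1}, a vertex of $N_F(z)$ has $s\le2/\theta-2$ neighbours in $N_F(z)$. Hence, in any set that misses at most $(\theta-2\gamma)k$ indices, it has at least
\[
k-(s+2)(\theta-2\gamma)k/2\ge2\gamma k
\]
allowed choices. Applying this to $\Gamma(v)$, and~\eqref{eq:list} to $z$, we obtain at least $(2\gamma k)^{q+1}\ge2ck^{q+1}$ allowed assignments. So every vertex $v$ is suited by at least $ck$ indices.

Call $v\in V_i$ \emph{typical} if $|N_R(i)\setminus\Gamma(v)|\le\sqrt\eps k$. By regularity, all but at most $\sqrt\eps m$ vertices of $V_i$ are typical. Choosing inside $N_R(i)\cap\Gamma(v)$ shows that $i$ suits every typical $v\in V_i$. In particular, each $i$ has at least $ck^q$ patterns. Put the typical vertices of $V_i$ into $U_i$. Add the at most $2\sqrt\eps n$ other vertices one by one, each to a set $U_i$ that has received the fewest additions among those whose index suits it. Each set receives at most $2\sqrt\eps n/(ck)+1$ additions, so $|U_i\mathbin\triangle V_i|\le\eps^{1/3}m$.

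\smallskip\noindent\emph{The balls.}
Give each index $i$ to $\lceil\nu m\rceil$ vertices $z\in Z$, and give each of their neighbourhoods an independent uniformly random pattern for $i$. Assign $\lceil n^{2/3}\rceil$ transfer centres $z$ to each $(i,j)\in[k]^2$. For such a centre put $\chi(z)=i$, and give each vertex of $N_F(z)$ an index that is allowed for the sequence formed by $i$, $j$, and the indices of its earlier neighbours in $N_F(z)$. This is possible by~\ref{L1} and~\eqref{eq:list}, and it lets us change $\chi(z)$ to $j$ later. Every other vertex of a ball chooses an allowed index uniformly at random.

Each random choice takes a given value with probability at most $1/(ck)$, and different balls are independent. By Hoeffding's inequality there is an outcome that satisfies~\ref{P4} and in which each index is used at most $\sqrt\nu m/2$ times. Fix it. Then~\ref{P3} will hold as well.

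\smallskip\noindent\emph{The remaining vertices.}
Let $t_i$ be $|U_i|$ minus the number of vertices that already have index $i$, so that $t_i\ge(1-\gamma)n/k$. We check the condition of Lemma~\ref{lem:hall} for the lists of allowed indices. We take $\ell_x=k$ if $x$ has at most one earlier neighbour, and otherwise the bound in~\eqref{eq:list}, rounded up.

Let $|B|=\beta k<k$. If $\beta<2\gamma$, then no vertex has $\ell_x\le|B|$. So let $\beta\ge2\gamma$. At most $2\nu T\Delta n\le\gamma n$ vertices have a neighbour in a ball. Any other vertex with $\ell_x\le|B|$ has $j\ge2$ neighbours in earlier layers, where $1-j\theta/2\le\beta-2\gamma$. By~\ref{L2} there are at most $(\beta-2\gamma)n$ of these. The total is at most $(\beta-\gamma)n\le\sum_{i\in B}t_i$, as required.

Run the random process of Lemma~\ref{lem:hall}. Changing the variables $\xi_{x,i}$ of one vertex $x$ affects only vertices on increasing paths from $x$, and so at most $T$ choices. By McDiarmid's inequality, in some outcome every $i$ is chosen $t_i\pm n^{3/5}$ times. Changing the indices of at most $kn^{3/5}\le n^{2/3}$ transfer centres removes these errors and gives~\ref{P1}.
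\end{proof}

\section{Proof of Theorem~\ref{thm:poly}}\label{sec:poly}

We start with fresh notation. Let $r=\Delta+1\ge3$. In this section $a\ll a'$ means that $a\le(a'/r)^{C_0}$ for a sufficiently large absolute constant $C_0$.

When $\Delta$ is large, one choice in the process of Lemma~\ref{lem:hall} may affect all later ones, so we have no concentration. Instead we will construct partial embeddings that change only a little when a parameter moves. The following lemma does this by letting the choices change a few at a time.

\begin{lem}\label{lem:stagger}
Let $P\subseteq\mathbb R^k$ be a convex polytope, let $O_z$ be an open neighbourhood of $z$ for each $z\in P$, and let $N\ge1$. Then there are maps $z_1,\dots,z_N\colon P\to P$ such that, for each $u\in P$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $u\in O_{z_i(u)}$ for all $i$;
\item $[N]$ splits into at most $k+1$ intervals on each of which $i\mapsto z_i(u)$ is constant;
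\item all but at most $k$ of the maps $z_i$ are constant in a neighbourhood of $u$.
\end{enumerate}
\end{lem}

\begin{proof}
Triangulate $P$ so finely that the star of each vertex $v$ lies in some $O_{z(v)}$. List the vertices as $v_1,v_2,\dots$, and let $\lambda_1,\lambda_2,\dots$ be the barycentric coordinates. Put $z_i(u)=z(v_j)$, where $j$ is minimal with $\lambda_1(u)+\dots+\lambda_j(u)\ge(i-\frac12)/N$. Then $\lambda_j(u)>0$, which gives (i). At most $k+1$ coordinates of $u$ are positive, which gives (ii). The map $z_i$ is constant near $u$ unless $(i-\frac12)/N$ is one of the partial sums, and these take at most $k$ values in $(0,1)$.
\end{proof}

We now describe the setting for our second version of Hall's theorem. Let $F\in\cF(n,\Delta)$, and let $G$ have $n$ vertices. Suppose that a set $X_0\subseteq V(F)$ has been embedded, and let $Y$ be the set of unused vertices of $G$. Let $X_1,\dots,X_m$ be disjoint independent sets of $F-X_0$ with union $X$, such that no edge joins $X_0$ to $X_1$. For a partial map $f\colon X\to Y$ and $x\in X_t$, the \emph{list} $L_f(x)$ is the common neighbourhood in $Y$ of the images of those neighbours of $x$ in $X_0\cup\dots\cup X_{t-1}$ that have one.

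Some disjoint pairs in $X_1$ are \emph{marked}. Some pairs in $Y$ are \emph{close}, and any $2r$ vertices of $Y$ include a close pair. We call $f$ \emph{proper} if it sends every marked pair in its domain to a close pair.

\begin{lem}\label{lem:bulk}
Let $1/n\ll\eta,1/m$. Suppose that $|L_f(x)|\ge\ell_x$ for every proper $f$ and every $x\in X$, and that
\begin{equation}\label{eq:hall}
|\{x\in X:\ell_x\le s\}|\le s\qquad\text{for all real }s\ge0.
\end{equation}
Then the embedding of $X_0$ extends to all but at most $\eta n$ vertices of $X$.
\end{lem}

\begin{proof}
We may assume that $\eta<1$. Put $\xi=(\eta/10)^2$. Let $\cB$ be the family of all unions of at most $1/\xi$ sets, each of which is the common neighbourhood in $Y$ of at most $\Delta$ vertices. Then $\emptyset,Y\in\cB$ and $\log|\cB|=O(r\xi^{-1}\log n)$. Say that $x$ is \emph{inside $B$ under $f$} if $|L_f(x)\setminus B|\le\xi n$. For $X'\subseteq X_t$ and $Y'\subseteq Y$ define
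\[
\df_f(X',Y')=\max_{B\in\cB}\big(|\{x\in X':x\text{ is inside $B$ under }f\}|-|Y'\cap B|\big).
\]
For any $S\subseteq X'$, greedily adding lists of vertices of $S$ produces a set $B\in\cB$ with $B\subseteq\bigcup_{x\in S}L_f(x)$ and all of $S$ inside $B$. By Hall's theorem, all but at most $\df_f(X',Y')$ vertices of $X'$ can therefore be matched into $Y'$ within their lists.

\step1 We reduce the dimension. This is a simple case of known estimates for Gelfand widths; see~\cite{CP}. Let $\cK\subseteq\mathbb R^{[m]\times Y}$ be the convex hull of the vectors $(\mathbf1_{B_1},\dots,\mathbf1_{B_m})$ with $B_t\in\cB$. Apply Lemma~\ref{lem:JL} to these vectors with $\delta=(\xi/(2m))^2$ to obtain a linear map $\Pi$ into $\mathbb R^k$. If $a,a'\in\cK$, then $a-a'$ is a combination of these vectors whose coefficients have absolute sum at most $2$. So $\Pi a=\Pi a'$ implies $\|a-a'\|_2^2\le4\delta mn$, and hence
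\begin{equation}\label{eq:fibre}
\|a-a'\|_1\le\xi n.
\end{equation}
Let $P=\Pi\cK$. Lifting the vertices of a triangulation of $P$ and extending affinely gives a continuous map $a\colon P\to\cK$ with $\Pi a(u)=u$. Put
\[
b=\lceil100rm^2(k+1)^2/\eta\rceil,\qquad\Lambda=3kmrn/b.
\]
The numbers $k$, $b$, and $\log|\cB|$ are bounded by a polynomial in $r$, $m$, $1/\eta$, and $\log n$, so they are at most $n^{1/100}$.

Consider an ordered set of at most $n$ elements and a family of its subsets. A labelling of the set by $[b]$ is \emph{fair} for the family if, for every member $A$ and every interval $I$, each label occurs $|A\cap I|/b\pm n^{2/3}$ times in $A\cap I$. By Hoeffding's inequality, every family of at most $m(|\cB|+1)$ sets has a fair labelling. We fix orders on $Y$ and on each $X_t$.

\step2 For each $u\in P$ we share $Y$ among the layers. For $z\in P$ and $y\in Y$, let $t_z(y)$ be an index $t$ that maximises $a(z)_t(y)$. Let $j_z$ be a labelling of $Y$ that is fair for the sets $\{y\in B:t_z(y)=t\}$, where $B\in\cB$ and $t\in[m]$. Apply Lemma~\ref{lem:stagger} with the index set $Y$ and $O_z=\{u:\|a(u)-a(z)\|_\infty<\xi\}$. At the point $u$, give $y$ the label $(t_z(y),j_z(y))$, where $z=z_y(u)$. This partitions $Y$ into sets $Y_{t,j}(u)$. With $Y_t(u)=\bigcup_jY_{t,j}(u)$ we have
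\begin{gather}
|Y_{t,j}(u)\cap B|=|Y_t(u)\cap B|/b\pm(k+1)n^{2/3}\qquad\text{for }B\in\cB,\label{eq:Yfair}\\
a(u)_t(y)\ge\max_sa(u)_s(y)-2\xi\qquad\text{for }y\in Y_t(u).\label{eq:best}
\end{gather}
Near any point of $P$, all but at most $k$ of these labels are constant.

\step3 Layer by layer, we construct proper injective partial maps $f_u$ for $u\in P$ with the following two properties. Write $\df_t(u)=\df_{f_u}(X_t,Y_t(u))$, and call $x$ \emph{bad at $u$} if $f_u(x)$ is undefined or not in $L_{f_u}(x)$.
\begin{enumerate}[label=(\textbf{S\arabic*})]
\item\label{S1} Each $z\in P$ has a neighbourhood in which $f_u$ differs from $f_z$ on at most $3kn/b$ vertices of each layer. In particular, at most $\Lambda$ vertices have different lists under $f_u$ and $f_z$.
\item\label{S2} At most $\df_t(u)+5(k+1)\Lambda$ vertices of $X_t$ are bad at $u$.
\end{enumerate}

Suppose that the layers before $X_t$ have been treated. We first split $X_t$ into $b$ parts. If $t\ge2$, choose for each $z$ a labelling that is fair for $X_t$ and for the sets $\{x\in X_t:x\text{ is inside $B$ under }f_z\}$ with $B\in\cB$. Apply Lemma~\ref{lem:stagger} with the index set $X_t$ and the neighbourhoods from~\ref{S1}. At $u$, give $x$ the label chosen for it by $z_x(u)$. This defines parts $X_{t,j}(u)$ of size at most $2n/b$. If $t=1$, all lists equal $Y$, and we use fixed parts of size $|X_1|/b\pm2$ that keep marked pairs together.

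We claim that
\begin{equation}\label{eq:split}
\sum_j\df_{f_u}(X_{t,j}(u),Y_{t,j}(u))\le\df_t(u)+2(k+1)(\Lambda+bn^{2/3}).
\end{equation}
Let $E$ be the set of $x\in X_t$ that have different lists under $f_u$ and $f_{z_x(u)}$, with $E=\emptyset$ if $t=1$. Then $|E|\le(k+1)\Lambda$. By fairness on each of the at most $k+1$ intervals, and by~\eqref{eq:Yfair}, the $j$th term of the sum is at most
\[
|E\cap X_{t,j}(u)|+(\df_t(u)+|E|)/b+2(k+1)n^{2/3}.
\]
Summing over $j$ gives~\eqref{eq:split}.

For each $z$ and $j$, choose a matching $M_j(z)$ of $X_{t,j}(z)$ into $Y_{t,j}(z)$ within the lists under $f_z$ that misses at most $\df_{f_z}(X_{t,j}(z),Y_{t,j}(z))+2r$ vertices. For $t=1$ we can make it proper, by assigning marked pairs and single vertices greedily while at least $2r$ images remain. Apply Lemma~\ref{lem:stagger} with the index set $[b]$ and with neighbourhoods $O_z$ in which at most $\Lambda$ lists, $k$ labels in $X_t$, and $k$ labels in $Y$ differ from those at $z$. Put $f_u(x)=y$ if, for some $j$,
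\[
x\in X_{t,j}(u),\qquad y\in Y_{t,j}(u),\qquad xy\in M_j(z_j(u)).
\]
This map is injective and proper.

Near a given point, $f_u(x)$ can change only if $x$ is one of the $k$ vertices whose label is not constant, if it lies in one of the $k$ parts for which $z_j$ is not constant, or if its partner in its matching is one of the $k$ vertices of $Y$ whose label is not constant. These are at most $k+2kn/b+kb\le3kn/b$ vertices, so~\ref{S1} holds.

For~\ref{S2}, consider one of the at most $k+1$ points $z$ among the $z_j(u)$, and the parts $j$ that use it. Passing from $z$ to $u$ changes at most $\Lambda+2k$ lists and labels. Each change creates at most one bad vertex in these parts, and decreases the sum of their deficiencies by at most one. So the number of bad vertices exceeds the left side of~\eqref{eq:split} by at most $2rb+2(k+1)(\Lambda+2k)$. This gives~\ref{S2}.

\step4 We find a point at which the deficiencies are small. For each $z$, let $B_t(z)\in\cB$ attain the maximum in $\df_t(z)$. Take a finite partition of unity $(\psi_z)$ on $P$ such that, when $\psi_z(u)>0$, at most $\Lambda$ lists and $k$ labels in $Y$ differ between $u$ and $z$. Then
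\[
g(u)=\sum_z\psi_z(u)\,(\mathbf1_{B_1(z)},\dots,\mathbf1_{B_m(z)})
\]
is a continuous map from $P$ to $\cK$. By Brouwer's theorem there is a $u\in P$ with $\Pi g(u)=u$. Fix it, write $g=g(u)$, and put $w(y)=\max_tg_t(y)$. By~\eqref{eq:fibre} we have $\|g-a(u)\|_1\le\xi n$, so~\eqref{eq:best} gives
\begin{equation}\label{eq:supply}
\sum_t\sum_{y\in Y_t(u)}g_t(y)\ge\sum_{y\in Y}w(y)-3\xi n.
\end{equation}

For $x\in X_t$, let $c_x$ be the sum of $\psi_z(u)$ over those $z$ for which $x$ is inside $B_t(z)$ under $f_u$. If $\psi_z(u)>0$, then $B_t(z)$ attains the maximum in $\df_t(u)$ up to an error of $2(\Lambda+k)\le4\Lambda$. Averaging over $z$ yields
\begin{equation}\label{eq:dual}
\df_t(u)\le\sum_{x\in X_t}c_x-\sum_{y\in Y_t(u)}g_t(y)+4\Lambda.
\end{equation}
The definition of $c_x$ implies that $\sum_{y\in L_{f_u}(x)}\max\{0,c_x-w(y)\}\le\xi n$. So if $c_x>s+\sqrt\xi$, then all but at most $\sqrt\xi n$ vertices $y$ of the list of $x$ have $w(y)>s$. By~\eqref{eq:hall},
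\[
|\{x:c_x>s+\sqrt\xi\}|\le|\{y:w(y)>s\}|+\sqrt\xi n.
\]
Integrating over $s\in[0,1]$ gives $\sum_xc_x\le\sum_yw(y)+2\sqrt\xi n$. Together with~\eqref{eq:supply}, \eqref{eq:dual}, and~\ref{S2}, this shows that at most $2\sqrt\xi n+3\xi n+9m(k+1)\Lambda\le\eta n$ vertices are bad at $u$. The restriction of $f_u$ to the other vertices is the required embedding.
\end{proof}

The random ordering alone leaves no slack in~\eqref{eq:hall}. We use the absence of $K_r$ to gain enough slack for a reservoir.

\begin{proof}[Proof of Theorem~\ref{thm:poly}\textup{(a)}]
Choose negative powers of $r$ with $1/n\ll\eta\ll\nu\ll\sigma\ll\tau\ll1/r$. By taking $C$ large we may assume that each vertex of $G$ has at most $\theta n$ non-neighbours, counting itself, where $\theta=1/r+\nu$. Any $\Delta$ vertices then have at least $(1/r-\Delta\nu)n$ common neighbours.

As long as possible, add an edge to $F$ between two vertices of degree less than $\Delta$ at distance at least $3$. This creates no triangle. Afterwards all but at most $r^2$ vertices have degree $\Delta$. Since $F$ is $K_r$-free, each such vertex $x$ has two non-adjacent neighbours $u_x$ and $u_x'$.

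\step1 We order $V(F)$ by independent uniform labels in $[0,1]$. Let $d^-(x)$ be the number of earlier neighbours of $x$, and call $x$ a \emph{source} if $d^-(x)=0$. Then $\mathbb P(d^-(x)\ge j)\le1-j/r$ for $1\le j\le\Delta$. For a vertex $x$ of degree $\Delta$ we consider two further events.
\begin{itemize}
\item The labels of $u_x$ and $u_x'$ are below $1/(4r)$, and all other labels in $N[x]\cup N(u_x)\cup N(u_x')$ are above it. This has probability at least $1/(64r^2)$. Given this event, $u_x$ and $u_x'$ are sources and $d^-(x)$ is uniform on $\{2,\dots,\Delta\}$.
\item The labels of $u_x',x,u_x$ are increasing and below $1/(4r)$, and those of the other neighbours of $u_x$ are above it. This has probability at least $1/(512r^3)$. Given this event, $N[u_x]$ contains no source.
\end{itemize}
Divide $[0,1]$ into $m_0=\lceil2r/\eta\rceil$ equal intervals, and call a vertex \emph{crowded} if its label shares an interval with that of a neighbour. This has probability at most $\eta/2$. By McDiarmid's inequality we can fix labels for which all the corresponding counts are within $n^{2/3}$ of their means.

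Choose an independent set of $\lceil\sigma n\rceil$ vertices whose closed neighbourhoods contain no source, and move it to the front. These vertices become sources, the old sources remain sources, and $d^-$ changes for at most $\Delta\lceil\sigma n\rceil$ other vertices. Now
\begin{equation}\label{eq:order}
|\{x:d^-(x)\ge1\}|\le\Big(1-\frac1r-\frac\sigma2\Big)n,\qquad|\{x:d^-(x)\ge j\}|\le\Big(1-\frac jr+r\sigma\Big)n\quad(2\le j\le\Delta).
\end{equation}
For $2\le j\le\Delta$, greedily choose a set $Z_j$ of $\lceil\tau n\rceil$ vertices $x$ with $d^-(x)=j$ for which $u_x$ and $u_x'$ are sources. We can do this so that all the pairs $\{u_x,u_x'\}$ are disjoint, because each choice excludes at most $2\Delta$ others.

\step2 We embed a reservoir. Let $Z$ be a set of $\lceil\nu n\rceil$ vertices of degree $\Delta$ at pairwise distance at least $4$, and let $X_0=\bigcup_{z\in Z}N_F[z]$, so that $|X_0|\le2r\nu n$. We treat the sets $N_F[z]$ in turn, regarding each as a copy of $K_r$ without the edge $u_zu_z'$. Its vertices are embedded one at a time, ending with $u_z,u_z',z$. Each goes to a uniformly random unused common neighbour of the images of its earlier neighbours in this copy.

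Fix a vertex $v$ of $G$ and the common neighbourhood $L$ of at most $\Delta$ vertices. Let $y$ be one of the at least $n/(3r)$ vertices of $L$ that are unused when we start on $N_F[z]$. A vertex with $r-q$ earlier neighbours in the copy has at least $(q-\frac1{4r})n/r$ choices, and at most $(2+\frac1{4r})n/r$ of them lie outside $N_G(v)\cap N_G(y)$. On $N_F(z)$ the parameter $q$ takes the values $r,r-1,\dots,3$ and then $3$ again. So $N_F(z)$ is mapped into $N_G(v)\cap N_G(y)$ with probability at least
\[
\Big(1-\frac1{2r}\Big)^{\Delta}\cdot\frac13\prod_{q=3}^r\frac{q-2}q\ge\frac1{3r^2}.
\]
In that case $z$ is mapped to $y$ with probability at least $1/n$. We sum over $y$, and apply Chernoff's inequality and a union bound over the at most $(n+1)^r$ pairs $(v,L)$. This gives an embedding $f$ of $X_0$ such that, for all $v$ and $L$,
\begin{equation}\label{eq:res}
|\{z\in Z:f(z)\in L\text{ and }f(N_F(z))\subseteq N_G(v)\}|\ge\nu n/(20r^3)>2\eta n.
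\end{equation}

\step3 We apply Lemma~\ref{lem:bulk}. The \emph{rim} is the set of vertices outside $X_0$ with a neighbour in $X_0$, and has size at most $2r^2\nu n$. Let $X_1$ be the set of sources outside $X_0$ and the rim. Of the other vertices outside $X_0$ and the rim, set aside the at most $\eta n$ crowded ones, and divide the rest into the next $m_0$ layers by the intervals of their labels. The last $r$ layers are the classes of a proper colouring of the rim.

Mark the pairs $\{u_x,u_x'\}\subseteq X_1$ with $x\in Z_2\cup\dots\cup Z_\Delta$. Call two vertices of $Y$ close if the union of their non-neighbourhoods has size at most $(2\theta-1/(4r^2))n$. Any $2r$ vertices include a close pair: enlarge their non-neighbourhoods to size $\lfloor\theta n\rfloor$, and note that by inclusion--exclusion two of these sets share at least $n/(4r^2)$ vertices. We may therefore take
\[
\ell_x=\begin{cases}
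|Y|&\text{for }x\in X_1,\\
n/(2r)&\text{for $x$ in the rim},\\
(1-j/r+1/(4r^2)-3r\nu)n&\text{for the other }x\in Z_j,\\
(1-d^-(x)/r-3r\nu)n&\text{for all remaining }x.
\end{cases}
\]
The third bound also holds when $u_x$ or $u_x'$ has no image or lies in the rim, because $x$ then has fewer constraints.

Condition~\eqref{eq:hall} is clear for $s<n/(2r)$ and for $s\ge|Y|$. For other $s$, let $j\ge1$ be minimal with $(1-j/r-3r\nu)n\le s$. Outside the rim, only vertices with $d^-(x)\ge j$ can have $\ell_x\le s$. If $j=r$, only the rim is counted. If $j=1$, the first bound in~\eqref{eq:order} suffices, as $\nu\ll\sigma$. If $2\le j\le\Delta$, the count is at most $(1-j/r+r\sigma+2r^2\nu)n$. This is at most $s$ when $s\ge(1-j/r+1/(4r^2)-3r\nu)n$. For smaller $s$ we may subtract $|Z_j|\ge\tau n$, which suffices as $\nu\ll\sigma\ll\tau$. So Lemma~\ref{lem:bulk} extends $f$ to all but at most $2\eta n$ vertices of $F$.

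\step4 We insert the missing vertices one at a time. Let $x$ be missing, let $v$ be an unused vertex of $G$, and let $L$ be the common neighbourhood of the images of the embedded neighbours of $x$. By~\eqref{eq:res} there is a $z\in Z$, not moved so far, with $f(z)\in L$ and $f(N_F(z))\subseteq N_G(v)$. Move $z$ to $v$, and embed $x$ in its place. The neighbours of $z$ lie in $X_0\setminus Z$ and are never moved, so we again have an embedding. In the end $F$ is embedded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}\textup{(b)}]
Let $C_1$ be a constant for which (a) holds, and let $C$ be much larger. Every copy of $K_r$ in $F$ is a component. So $F$ consists of $t$ copies of $K_r$ and a $K_r$-free graph $F'$ on $N\ge r^C$ vertices.

As in~\cite{LY}, we partition the host into cliques. The complement of $G$ has maximum degree less than $\lceil n/r\rceil$. Add fewer than $r$ universal vertices to $G$ to make its order divisible by $r$, apply the Hajnal--Szemer\'edi theorem, and delete the cliques that contain new vertices. This leaves $q\ge(n-r^2)/r\ge t$ disjoint copies of $K_r$ in $G$. Choose $t$ of them uniformly at random, and let $S$ be the set of the other $N$ vertices of $G$.

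Given that $v\in S$, the expected number of non-neighbours of $v$ in $S$ is at most $r^2+\frac nr\cdot\frac{q-t}q\le N/r+2r^2$. Each clique contributes at most $r$ to this number. By Hoeffding's inequality for sampling without replacement, it exceeds $(1/r+r^{-C_1})N$ with probability at most $\exp(-r^{-2C_1-2}N/2)<1/N$. Since $\sum_v\mathbb P(v\in S)=N$, some choice has $\delta(G[S])\ge(1-1/r-r^{-C_1})N$. By (a), $G[S]$ contains $F'$, and so $G$ contains $F$.
\end{proof}

\end{document}
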